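\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\vv}{\mathbf v}
\newcommand{\sy}{\mathsf y}
\newcommand{\wV}{\mathsf w_V}
\newcommand{\wS}{\mathsf w_S}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ini}{\mathrm{in}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diag}{diag}
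\renewcommand{\Re}{\operatorname{Re}}

\title[Free-boundary IPM equations on an inclined bed]{Inviscid damping for the free-boundary incompressible porous media equations on an inclined bed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the free-boundary incompressible porous media equations in a two-dimensional periodic layer over an inclined bed, where the stratified steady states are shear flows.
For every slope and every strictly stable $C^2$ density profile, we prove global well-posedness and nonlinear inviscid damping, with or without surface tension.
The perturbations are small, analytic along the bed and $H^2$ across it, and they need not vanish near the bed or the free surface.
The density gradient is asymptotic to a freely sheared profile.
On the boundary it relaxes like $(\log t)^{-\theta}$ for every $\theta<1$, and this estimate fails for $\theta>1$.
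We also justify the vanishing-surface-tension limit uniformly for all time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A layer of fluid in a porous medium over a horizontal bed is in stable equilibrium when its density decreases with height.
If the bed is tilted, by however small an angle, the layer flows downhill and the heavier strata overtake the lighter ones.
The shear then switches off the damping on which the stability theory of the incompressible porous media (IPM) equation rests.
We prove that these flows are nevertheless asymptotically stable for the free-boundary problem.
The mechanism is phase mixing, and its interaction with the bed and the free surface makes the relaxation logarithmically slow.

\subsection{The free-boundary IPM equations on a slope}

Let $\alpha\in(0,\pi/2)$ be the inclination of the bed.
We take $x\in\T=\R/2\pi\mathbb Z$ along the bed and $y$ normal to it.
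The fluid occupies $\Omega_{f(t)}=\{-1<y<f(t,x)\}$, and its velocity, pressure, and density are periodic in $x$ and satisfy
\begin{equation}\label{eq:IPM}
\begin{cases}
u+\nabla p=\rho\,(\sin\alpha,-\cos\alpha),\qquad \diver u=0&\text{in }\Omega_{f(t)},\\
\partial_t\rho+u\cdot\nabla\rho=0&\text{in }\Omega_{f(t)},\\
u_2=0&\text{on }y=-1,\\
p=\sigma H(f),\qquad \partial_tf=u_2-u_1f_x&\text{on }y=f(t,x).
\end{cases}
\end{equation}
Here $\sigma\ge0$ is the surface tension and $H(f)=-\partial_x(f_x/\sqrt{1+f_x^2})$.
For $\alpha=0$ this is the system studied in \cite{LN,WY}.

Let $I=(-1,0)$ and fix a density profile with
\begin{equation}\label{eq:profile}
\gamma\in C^2(\overline I),\qquad \gamma'<0\ \text{ on }\overline I,\qquad \gamma(0)>0 .
\end{equation}
Set $U=\gamma\sin\alpha$ and $b=-\gamma'\cos\alpha>0$.
Then $f=0$, $\rho=\gamma(y)$, $u=(U(y),0)$, $p=\cos\alpha\int_y^0\gamma$ is a steady solution of \eqref{eq:IPM}.

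\subsection{The reduced system in density coordinates}

As in \cite[Section~6]{WY}, we consider densities that decrease in $y$ and are constant on each boundary, and we describe them by the displacement $\eta$ of their level curves:
\[
\rho(t,x,z+\eta(t,x,z))=\gamma(z),\qquad \Phi(x,z)=(x,z+\eta),\qquad (x,z)\in\T\times I .
\]
Thus $\eta|_{z=-1}=0$ and $\eta|_{z=0}=f$.
Write $J=1+\eta_z$ and $u\circ\Phi=(U(z)+w,v)$, and define
\[
\vv=(W,V)=(Jw,\ v-\eta_xw),\qquad
\Pi=p\circ\Phi+\cos\alpha\Bigl(\int_0^z\gamma+\gamma(z)\eta\Bigr).
\]
By the chain rule, Darcy's law becomes $\Pi_x=-w-\eta_xv$ and $\Pi_z=-Jv-b\eta$.
Transport of the density becomes $\eta_t+(U+w)\eta_x=v$, and incompressibility becomes $\partial_x(J(U+w))+\partial_z(v-(U+w)\eta_x)=0$.
Therefore \eqref{eq:IPM} is equivalent to
\begin{equation}\label{eq:system}
\begin{cases}
\eta_t+U\eta_x=V,\qquad W_x+V_z=U'\eta_x,\\
\vv+\nabla\Pi+b\eta e_2=-G,\\
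\eta|_{z=-1}=0,\qquad \Pi|_{z=0}=(\gamma(0)\cos\alpha-\sigma\partial_x^2)f+\vartheta,\qquad f=\eta|_{z=0},
\end{cases}
\end{equation}
with the sources
\begin{equation}\label{eq:sources}
G=\mathsf B(\nabla\eta)\vv,\qquad
\mathsf B=\begin{pmatrix}\frac{\eta_x^2-\eta_z}{1+\eta_z}&\eta_x\\ \eta_x&\eta_z\end{pmatrix},\qquad
\vartheta=\sigma\partial_xn(f_x),\qquad n(\xi)=\xi-\frac{\xi}{\sqrt{1+\xi^2}} .
\end{equation}
The $x$-average of $V$ vanishes, so the $x$-average of $\eta$ is conserved.

\subsection{Previous results}

The horizontal equilibria of IPM in a fixed domain are well understood.
Their asymptotic stability was proved by Elgindi \cite{Elgindi} in the plane and on the torus, and by Castro--C\'ordoba--Lear \cite{CCL} in a strip.
For results at lower regularity and for instability criteria, see Park \cite{Park}, Banihashemi--Mohammadkhani--Nguyen \cite{BMN}, and Bianchini--Crin-Barat--Shou--Wang \cite{BCSW}; the last paper also uses density coordinates.
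Away from equilibrium, smooth solutions can blow up.
This was shown with a source by C\'ordoba--Mart\'inez-Zoroa \cite{CMZ} and without one by Zheng \cite{Zheng} and Dai \cite{Dai}.

The free-boundary problem was introduced by Latocca--Nguyen \cite{LN}, who proved local well-posedness for $\sigma=0$.
Wan--Yang \cite{WY} treated $\sigma>0$ and justified the limit $\sigma\to0$ locally in time.
For fixed $\sigma>0$, they also proved global well-posedness near a strictly stratified equilibrium over a horizontal bed.
Theirs is the work closest to ours.
All these stability theorems concern a fluid at rest.

Rogerson--Meiburg \cite{RM} studied the effect of tangential shear on the linear stability of miscible porous media flow.
The total amplification of a plane wave by a tilted affine density is computed in \cite[Section~1]{Zheng}.
We know of no earlier nonlinear stability theorem for the shear flows of \eqref{eq:IPM}, with either a rigid or a free upper boundary.

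Nonlinear inviscid damping for the Euler equations was established near Couette flow by Bedrossian--Masmoudi \cite{BM}.
Ionescu--Jia \cite{IJ} and Masmoudi--Zhao \cite{MZ} extended it to monotone shear flows in a channel, assuming that the perturbation and the curvature of the shear are supported away from the walls.
Zillinger \cite{Zillinger} showed that walls limit the regularity of the sheared profile even for the linearized equation.
For Couette flow, He--Iyer--Zhao \cite{HIZ} relaxed the support condition to vanishing of infinite order.
For IPM no support condition avoids the boundary effects: Theorem~\ref{thm:sharp} below exhibits them for data supported in the interior.

\subsection{Main results}

We write $F_k(z)$ for the Fourier coefficients of $F(x,z)$ in $x$, and set
\[
|F|_r=\sum_{k\in\mathbb Z}e^{r|k|}\|F_k\|_{C(\overline I)} .
\]
Fix $r>0$ and $\theta\in[\frac12,1)$, and let
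\[
\omega(t)=\log^\theta(e+|t|).
\]

\begin{definition}\label{def:data}
A real function $\eta^\ini$ on $\T\times I$ is a \emph{compatible initial datum} if $\eta^\ini|_{z=-1}=0$, its $x$-average vanishes for every $z$, and
\[
\varepsilon=\sum_ke^{2r|k|}\|\eta^\ini_k\|_{H^2(I)}<\infty .
\]
A solution of \eqref{eq:system}--\eqref{eq:sources} is \emph{tangentially analytic} if $J>0$ and both $\nabla\eta$ and $\vv$ are continuous in time for the norm $|\cdot|_{r/2}$.
\end{definition}

\subsubsection{Global well-posedness and inviscid damping}

\begin{theorem}[Global well-posedness]\label{thm:main}
Let $\alpha\in(0,\pi/2)$ and let $\gamma$ satisfy \eqref{eq:profile}.
There exist $\varepsilon_*,C>0$ with the following properties.
For every $\sigma\in[0,1]$ and every compatible datum with $\varepsilon\le\varepsilon_*$, the system \eqref{eq:system}--\eqref{eq:sources} has a unique global tangentially analytic solution.
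It defines a classical solution of \eqref{eq:IPM} with $\rho_y<0$, and
\begin{equation}\label{eq:main-bound}
\sup_{t\ge0}|\nabla\eta(t)|_r+\int_0^\infty\omega(t)|\vv(t)|_r\dd t\le C\varepsilon .
\end{equation}
The displacement and the velocity perturbation decay:
\begin{equation}\label{eq:main-decay}
\|\eta(t)\|_{L^\infty}+\|\vv(t)\|_{L^\infty}\le\frac{C\varepsilon}{\omega(t)},\qquad
\|\eta\|_{L^p(0,\infty;L^\infty)}\le C_p\varepsilon\quad\text{for every }p>1 .
\end{equation}
Moreover, there is a continuous function $a_\infty$ on $\T\times\overline I$, vanishing at $z=-1$ and $z=0$, such that
\begin{equation}\label{eq:main-scatter}
\sup_{x,z}\bigl|\eta_z(t,x+tU(z),z)-a_\infty(x,z)\bigr|\le\frac{C\varepsilon}{\omega(t)} .
\end{equation}
\end{theorem}

In physical variables, $f$, $\rho-\gamma(y)$ and $u-(U(y),0)$ tend to zero uniformly, and $\|u-(\rho\sin\alpha,0)\|_{L^\infty}$ is integrable in time.
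There is no smallness, convexity, or spectral assumption on $\gamma$.

\subsubsection{Vanishing surface tension}

\begin{theorem}[Vanishing surface tension for all time]\label{thm:sigma}
Let $\eta^\sigma$, $\sigma\in[0,1]$, be the solutions of Theorem~\ref{thm:main} with a common initial datum.
Then
\[
\lim_{\sigma\to0}\ \sup_{t\ge0}\|\nabla\eta^\sigma(t)-\nabla\eta^0(t)\|_{L^\infty}=0 .
\]
\end{theorem}

\subsubsection{Optimality of the logarithmic rate}

By \eqref{eq:main-scatter}, $\eta_z$ tends to zero on the bed at the rate $(\log t)^{-\theta}$.
The threshold $\theta=1$ is sharp.

\begin{theorem}[Optimality]\label{thm:sharp}
Fix $\alpha$, $\gamma$ and $\sigma$ as above.
There exists $Y^\ini\in C_c^\infty(I)$ such that the solutions $\eta^{(\tau)}$ with data $\tau\Re(e^{ix}Y^\ini)$ satisfy, for every $\theta'>1$,
\[
\lim_{\tau\to0^+}\ \sup_{t\ge0}\ \tau^{-1}\log^{\theta'}(e+t)\,\|\eta^{(\tau)}_z(t,\cdot,-1)\|_{L^\infty(\T)}=\infty .
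\]
\end{theorem}

\begin{remark}\label{rem:scope}
The zero-average condition selects $\gamma$ as the decreasing rearrangement of the initial density.
Our constants depend on $\gamma$ only through upper bounds for $\|\gamma\|_{C^2}$, $1/\min|\gamma'|$ and $1/\gamma(0)$.
Hence the condition can be removed, for data of mean depth one that are also small in $C^2$ in $z$, by taking $z+\frac1{2\pi}\int\eta^\ini\dd x$ as the new coordinate.

The proof also applies to a closed inclined channel.
One replaces the pressure condition by $\eta|_{z=0}=0$ and takes $\beta_+=0$ in Section~\ref{sec:boundary}.

We do not treat three dimensions or finite regularity in $x$, and the constants are not uniform as $\alpha\to0$.
Thus Theorem~\ref{thm:main} does not contain the horizontal theorem of \cite{WY}.
\end{remark}

\subsection{Proof strategy and organization}

From \cite{WY} we take the density coordinates, the velocity $\vv$, and the plan of proving a time-integrable velocity estimate for the linear system with prescribed sources.
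The linear estimate itself has to be different.
On the whole line with constant coefficients, the gradient of a wave $e^{ikx+i\xi z}$ is damped at the rate $bk^2/(k^2+\xi^2)$.
For $\alpha=0$ this rate is constant in time.
For $\alpha>0$ the frequency $\xi$ drifts at speed $-kU'$, and the total damping is only $\pi\cot\alpha$.
We therefore decompose all functions into wave packets, indexed by the time at which $\xi$ vanishes, and sum their amplitudes in $\ell^1$.

We first replace the two boundary conditions by transparent ones, as if homogeneous fluid lay on both sides of the layer.
For that problem, commutation with the vector field $\partial_z/U'+t\partial_x$, used for linear inviscid damping in \cite{WZZ}, shows that each packet generates an integrable velocity.
It also displaces the boundaries by an amount of order $1/t$.

The true boundary conditions are restored by solving a Volterra system, as in the theory of Landau damping \cite{MV}.
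The $1/t$ tail makes its symbol logarithmically infinite at the velocities of the two boundaries.
The inverse kernel then has mass $O(\log^{-2}T)$ on $[T,2T]$, which is barely summable.
Our bound for the boundary response to one packet loses a power of a logarithm.
The loss is proportional to the boundary value of the packet.
It is recovered in the nonlinear terms because $\nabla\eta$ itself decays on the boundary.
Finally, the loss of one tangential derivative is absorbed by a decreasing radius of analyticity, following Chemin \cite{Chemin}.

Section~\ref{sec:elliptic} solves the pressure problem and introduces the norms.
Sections~\ref{sec:transparent} and~\ref{sec:boundary} treat the transparent problem and the Volterra system.
Section~\ref{sec:linear} proves the linear estimate with sources.
Theorems~\ref{thm:main} and~\ref{thm:sigma} are proved in Section~\ref{sec:global}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}.

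Throughout, $\jp{a}=(1+a^2)^{1/2}$, $\|\cdot\|$ is the norm of $L^2(I)$, and $L^1_\omega=L^1(\omega(t)\dd t)$.
The boundaries are $z_+=0$ and $z_-=-1$.
We identify the index $\nu=\pm$ with $\pm1$ and write $U_\nu=U(z_\nu)$.
Implicit constants depend only on $\alpha$, $r$, $\theta$ and the bounds for $\gamma$ in Remark~\ref{rem:scope}.
In particular, they are independent of $k$, of $\sigma\in[0,1]$, and of all times.

\section{Elliptic estimates on the fixed domain}\label{sec:elliptic}

\subsection{The pressure problem at a fixed frequency}

Consider \eqref{eq:system} with prescribed $G$ and $\vartheta$, and with $\eta$ of zero $x$-average.
The mode $k=0$ gives $V_0=0$ and $W_0=-(G_1)_0$.
Negative modes follow by conjugation, so fix $k\ge1$.
We write $Y=\eta_k$, drop the subscript $k$ from the other unknowns, and set
\[
D=\partial_t+ikU,\qquad \mu=\tfrac12(iU'-b),\qquad \kappa=\kappa_k=k(\gamma(0)\cos\alpha+\sigma k^2).
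\]
Note that $1\lesssim\kappa\lesssim k^3$.
The quantities $P=\frac12(k\Pi+V)$ and $Q=\frac12(k\Pi-V)$ satisfy
\begin{equation}\label{eq:PQ-ode}
P'+kP=k\mu Y+\tfrac k2(iG_1-G_2),\qquad Q'-kQ=k\bar\mu Y-\tfrac k2(iG_1+G_2).
\end{equation}
Define
\[
T_+F(z)=k\int_{-1}^ze^{-k(z-z')}F(z')\dd z',\qquad T_-F(z)=k\int_z^0e^{-k(z'-z)}F(z')\dd z' .
\]
In terms of the \emph{incoming data} $h_+=Q(0)$ and $h_-=P(-1)$,
\begin{equation}\label{eq:PQ}
P=h_-e^{-k(z+1)}+T_+\bigl(\mu Y+\tfrac12(iG_1-G_2)\bigr),\qquad
Q=h_+e^{kz}-T_-\bigl(\bar\mu Y-\tfrac12(iG_1+G_2)\bigr).
\end{equation}
The evolution equations are
\begin{equation}\label{eq:evol}
DY=V=P-Q,\qquad D(Y')=-ikW,\qquad W=-i(P+Q)-G_1,
\end{equation}
and the boundary conditions are
\begin{equation}\label{eq:BC}
P=Q\quad\text{at }z=-1,\qquad P+Q=\kappa Y+k\vartheta\quad\text{at }z=0 .
\end{equation}
Given $(Y,G,\vartheta)$, the conditions \eqref{eq:BC} form a linear system for $h_\pm$ with determinant $1+e^{-2k}$.
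The term $\kappa Y(0)$ contributes $-\kappa\tanh(k)Y(0)$ to $V(0)$.
Since $T_\pm$ are contractions on $L^\infty$, we obtain
\begin{equation}\label{eq:sup}
\begin{aligned}
\|\vv_k\|_{L^\infty}&\lesssim\|\eta_k\|_{L^\infty}+\kappa|f_k|+\|G_k\|_{L^\infty}+k|\vartheta_k|,\\
|(\partial_t+ikU_++\kappa\tanh k)f_k|&\lesssim\|\eta_k\|_{L^\infty}+\|G_k\|_{L^\infty}+k|\vartheta_k| .
\end{aligned}
\end{equation}

For $k\in\mathbb Z$ and $\zeta\in\R$, set
\[
\|\phi\|_k=\jp k^{1/2}\|\phi\|+\jp k^{-1/2}\|\phi'\|,\qquad \|F\|_{k,\zeta}=\|e^{i\zeta U}F\|_k .
\]
Then $\|\phi\|_{L^\infty}\lesssim\|\phi\|_k$.

\begin{lemma}[Oscillating data]\label{lem:T}
For $k\ge1$, $\zeta\in\R$ and $\phi\in H^1(I)$, one has
\[
T_\pm(e^{-i\zeta U}\phi)=e^{-i\zeta U}\phi_1+\phi_2,\qquad \|\phi_1\|_k+\|\phi_2\|_k\lesssim\jp{\zeta/k}^{-1}\|\phi\|_k .
\]
Consequently, $\|T_\pm F\|_{k,\zeta}+\jp{\zeta/k}k^{1/2}\|T_\pm F\|\lesssim\|F\|_{k,\zeta}$.
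\end{lemma}

\begin{proof}
For $T_+$, take $\phi_1=k\phi/(k-i\zeta U')$.
Since $|U'|$ is bounded below, the factor $k/(k-i\zeta U')$ is $O(\jp{\zeta/k}^{-1})$ in $C^1$.
This gives the bound for $\phi_1$.
Integration by parts yields
\[
\phi_2=-e^{-k(z+1)}(e^{-i\zeta U}\phi_1)(-1)-k^{-1}T_+(e^{-i\zeta U}\phi_1').
\]
As $\|e^{-k(z+1)}\|_k\lesssim1$ and $\|T_+F\|_k\lesssim k^{1/2}\|F\|$, we have $\|\phi_2\|_k\lesssim\|\phi_1\|_k$.
The operator $T_-$ is treated in the same way.
The last assertion follows from $\|\phi_2\|_{k,\zeta}\lesssim\jp{\zeta/k}\|\phi_2\|_k$.
\end{proof}

\subsection{Wave packets and product estimates}

A \emph{packet} of frequency $k\in\mathbb Z$ at time $t$ is a function $e^{-i(kt-\lambda)U(z)}\phi(z)$, with \emph{label} $\lambda\in\R$ and \emph{amplitude} $\phi\in H^1(I)$.
For $k\ge1$, we call $c=\lambda/k$ its \emph{center}.
Free transport by $D$ preserves labels and amplitudes.
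Any function in $H^1(I)$ is, at time $t$, a packet with center $t$.

We use different weights for velocities and for the state $\nabla\eta$:
\[
\wV(t,c)=\omega(t)+\frac{\omega(c)^2}{\omega(t)},\qquad \wS(t,c)=\omega(c)+\frac{\omega(c)^2}{\omega(t)} .
\]
We have $1\le\omega(c)\lesssim\jp c^{1/8}$, $\omega(c+c')\lesssim\omega(c)+\omega(c')$, and $2\omega(c)\le\wV(t,c)$.
These imply, for $t\ge\tau\ge0$,
\begin{gather}
\omega(t+|c|)^2\lesssim\omega(t)\wV(t,c),\qquad \wV(t,t)=2\omega(t),\label{eq:w1}\\
\wS(t,c)\lesssim\wV(\tau,c),\qquad \wV(t,c)+\wV(t,t)\lesssim\wV(\tau,c)\jp{t-c}^{1/8},\label{eq:w2}\\
\wS(t,c+c')\lesssim\wS(t,c)\wS(t,c'),\qquad
\wV(t,c+c')+\omega(t+|c|+|c'|)\omega(c)\lesssim\wS(t,c)\wV(t,c').\label{eq:w3}
\end{gather}
Also, $\omega(\Lambda c)\lesssim\Lambda^{1/2}\omega(c)$ for $\Lambda\ge1$.

Taking the infimum over all representations $F=\sum_ne^{-i(kt-\lambda_n)U}\phi_n$, we define
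\begin{align*}
\|F\|_{\cV_k(t)}&=\inf\sum_n\wV\bigl(t,\lambda_n/\jp k\bigr)\|\phi_n\|_k,\\
\|F\|_{\cS_k(t)}&=\inf\sum_n\wS\bigl(t,\lambda_n/\jp k\bigr)\|\phi_n\|_k+\omega(t)\sum_\nu|F(z_\nu)| .
\end{align*}
The last term records the decay on the boundary.
Both norms dominate $\|F\|_{L^\infty}$, and $\|F\|_{\cV_k(t)}\gtrsim\omega(t)\|F\|_{L^\infty}$.
For bounded $k$ and $t$, all these norms are equivalent, and they vary continuously with $t$.
They define one Banach space $\mathfrak A\subset C(\overline I)$, on which $T_\pm$ and multiplication by $H^1$ functions are bounded.

\begin{lemma}[Products]\label{lem:product}
Let $k=l+m$ and $\Lambda=1+|l|+|m|-|k|$.
Then
\[
\|BF\|_{\cS_k(t)}\lesssim\Lambda^2\|B\|_{\cS_l(t)}\|F\|_{\cS_m(t)},\qquad
\|BF\|_{\cV_k(t)}\lesssim\Lambda^2\|B\|_{\cS_l(t)}\|F\|_{\cV_m(t)} .
\]
\end{lemma}

\begin{proof}
When two packets are multiplied, their labels add and their amplitudes multiply.
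Since $\jp l+\jp m\lesssim\Lambda\jp k$, we have
\begin{equation}\label{eq:amp}
\|\phi\psi\|_k\lesssim\Lambda^{1/2}\|\phi\|_l\|\psi\|_m,\qquad
\frac{|\lambda|+|\lambda'|}{\jp k}\lesssim\Lambda\Bigl(\frac{|\lambda|}{\jp l}+\frac{|\lambda'|}{\jp m}\Bigr).
\end{equation}
The sums over packets are now bounded by \eqref{eq:w3}.
For the boundary term, we estimate $F$ in $L^\infty$.
\end{proof}

\section{Linear estimates with transparent boundary conditions}\label{sec:transparent}

In this section $k\ge1$ and $G=0$, and we replace \eqref{eq:BC} by $h_+=h_-=0$.
The resulting \emph{transparent problem} is
\begin{equation}\label{eq:transparent}
DY=P-Q,\qquad P=T_+(\mu Y),\qquad Q=-T_-(\bar\mu Y).
\end{equation}
It is a linear ordinary differential equation in each of $C(\overline I)$ and $H^2(I)$.
Set
\[
\chi_\nu(t)=\frac1{1-i\nu U'(z_\nu)t} .
\]
The next proposition shows that the velocity is integrable in time, and it identifies the nonintegrable part of the boundary displacement.

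\begin{proposition}[Response to one packet]\label{prop:transparent}
Let $Y$ solve \eqref{eq:transparent} for $t\ge\tau$, with $Y(\tau)\in H^2(I)$.
For $c\in\R$, put
\begin{equation}\label{eq:NC}
N=\|Y'(\tau)\|_{k,k(\tau-c)}+k\|Y(\tau)\|_{k,k(\tau-c)},\qquad C_\nu=(Y'+\nu kY)(\tau,z_\nu).
\end{equation}
There is a function $g\ge0$ with
\begin{equation}\label{eq:g}
\int_\tau^\infty\jp{t-c}^{1/8}g\dd t+\Bigl(\int_\tau^\infty\jp{t-c}^{4/3}g^2\dd t\Bigr)^{1/2}\lesssim N
\end{equation}
for which the following statements hold.
\begin{enumerate}
\item Each of $kP(t)$ and $kQ(t)$ is the sum of two packets, with centers $c$ and $t$, whose amplitudes have $\|\cdot\|_k$ norm at most $g(t)$.
\item On the boundary,
\[
\nu kY(t,z_\nu)=C_\nu e^{-ikU_\nu(t-\tau)}\chi_\nu(t-c)+R_\nu(t),\qquad |R_\nu|\le g .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{1. The basic energy.}
For arbitrary incoming data, \eqref{eq:PQ-ode} and \eqref{eq:evol} give
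\begin{equation}\label{eq:two}
D(Y')=-k(P+Q),\qquad (P+Q)'=-k(P-Q)-kbY .
\end{equation}
An integration by parts therefore yields
\begin{equation}\label{eq:energy}
\frac12\frac{\dd}{\dd t}\bigl(\|Y'\|^2+k^2\|Y\|^2\bigr)+k^2\int_Ib|Y|^2=-k\Re\bigl[(P+Q)\overline Y\bigr]_{-1}^0 .
\end{equation}
In the transparent problem, $P+Q=\nu DY$ at $z_\nu$.
Hence
\[
E[Y]=\|Y'\|^2+k^2\|Y\|^2+k\sum_\nu|Y(z_\nu)|^2
\qquad\text{satisfies}\qquad
\frac{\dd}{\dd t}E[Y]=-2k^2\int_Ib|Y|^2 .
\]

\emph{2. The boundary identity.}
The operator $\Gamma=(U')^{-1}\partial_z+ik(t-c)$ commutes with $D$, and
\[
\|F\|_{k,k(t-c)}\asymp k^{1/2}\|F\|+k^{-1/2}\|\Gamma F\| .
\]
Write $\widetilde Y=\Gamma Y$, $\widetilde P=\Gamma P$ and $\widetilde Q=\Gamma Q$.
By \eqref{eq:evol} and \eqref{eq:two}, for arbitrary incoming data,
\begin{equation}\label{eq:C-evol}
D(Y'+\nu kY)=-2kh_\nu\qquad\text{at }z=z_\nu .
\end{equation}
Here $h_\nu=0$, so $Y'+\nu kY=C_\nu e^{-ikU_\nu(t-\tau)}$ at $z_\nu$.
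We eliminate $Y'$ between this identity and $U'\widetilde Y=Y'+ik(t-c)U'Y$, and find
\begin{equation}\label{eq:trace}
\nu kY(t,z_\nu)=\bigl(C_\nu e^{-ikU_\nu(t-\tau)}-U'(z_\nu)\widetilde Y(t,z_\nu)\bigr)\chi_\nu(t-c).
\end{equation}
Note that $|C_\nu|\lesssim N$.

\emph{3. The commuted energy.}
Since $\partial_z\Gamma=\Gamma\partial_z+(1/U')'\partial_z$, we have
\begin{gather*}
D\widetilde Y=\widetilde P-\widetilde Q,\qquad
D(\widetilde Y')=-k(\widetilde P+\widetilde Q)-k(1/U')'(P+Q),\\
(\widetilde P+\widetilde Q)'=-k(\widetilde P-\widetilde Q)-kb\widetilde Y+F,\qquad
F=(1/U')'(P+Q)'-k(b'/U')Y .
\end{gather*}
By \eqref{eq:two}, $\|F\|\lesssim k\|Y\|$.
The incoming data of the commuted system are $\widetilde Q(0)=k\bar\mu Y/U'$ and $\widetilde P(-1)=k\mu Y/U'$, evaluated at the respective endpoints.
Repeating Step~1, we obtain
\begin{equation}\label{eq:commuted}
\frac1{2k}\frac{\dd}{\dd t}E[\widetilde Y]+k\int_Ib|\widetilde Y|^2
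\lesssim k\|Y\|\|\widetilde Y\|+\|P+Q\|\|\widetilde Y'\|+k\sum_\nu|Y\widetilde Y|(z_\nu).
\end{equation}
For a large constant $A$, set
\[
\cE=AkE[Y]+k^{-1}E[\widetilde Y],\qquad \cD=k^3\|Y\|^2+k\|\widetilde Y\|^2\asymp k^2\|Y\|_{k,k(t-c)}^2 .
\]
Then $\cE(\tau)\lesssim N^2$.
The first term on the right of \eqref{eq:commuted} is absorbed by the dissipation when $A$ is large.
By Lemma~\ref{lem:T}, the second is $O(\jp{t-c}^{-1}(\cD\cE)^{1/2})$.
For the third, we use \eqref{eq:trace} and the trace inequality
\begin{equation}\label{eq:trace2}
|\widetilde Y(z_\nu)|^2\lesssim\|\widetilde Y\|\bigl(\|\widetilde Y\|+\|\widetilde Y'\|\bigr)\lesssim(\cD\cE)^{1/2}.
\end{equation}
Thus, for some $c_0>0$,
\[
\cE'+2c_0\cD\le C\jp{t-c}^{-1}\bigl((\cD\cE)^{1/2}+N(\cD\cE)^{1/4}\bigr)
\le c_0\cD+C\jp{t-c}^{-4/3}(\cE+N^2).
\]
Gronwall's inequality gives $\sup\cE+\int_\tau^\infty\cD\lesssim N^2$, uniformly in $c$.

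\emph{4. Conclusion.}
Take $g=C\jp{t-c}^{-1}\bigl(\cD^{1/2}+\sum_\nu|\widetilde Y(t,z_\nu)|\bigr)$.
Statement (1) follows from Lemma~\ref{lem:T}, and statement (2) from \eqref{eq:trace}.
By Step~3 and \eqref{eq:trace2}, $\cD^{1/2}$ is $O(N)$ in $L^2_t$ and $\widetilde Y(\cdot,z_\nu)$ is $O(N)$ in $L^4_t$.
H\"older's inequality now gives \eqref{eq:g}.
\end{proof}

\section{The boundary equation}\label{sec:boundary}

We next construct the operator that restores the conditions \eqref{eq:BC}.
Throughout this section, $k\ge1$, $G=0$ and $\vartheta=0$.

\subsection{The Volterra system}

Define the boundary displacement $\sy_\nu=\nu Y(z_\nu)$ and the \emph{outgoing data} $o_+=P(0)$, $o_-=Q(-1)$.
For $Y(-1)=0$, the conditions \eqref{eq:BC} read
\begin{equation}\label{eq:BC2}
\sy=\beta(o+h),\qquad \beta=\diag(\beta_+,\beta_-),\qquad \beta_+=1/\kappa\lesssim1,\qquad \beta_-=0 .
\end{equation}
Let $Y^\nu$ be the solution of \eqref{eq:transparent} with $Y^\nu(0)=-\nu e^{-k|z-z_\nu|}$.
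By \eqref{eq:PQ} and Duhamel's formula, a solution with incoming data $h(t)$ is
\begin{equation}\label{eq:superpose}
Y(t)=Y^0(t)+\sum_\nu\int_\tau^th_\nu(t')Y^\nu(t-t')\dd t',
\end{equation}
where $Y^0$ is the transparent solution with the same value at time $\tau$.
Therefore
\begin{equation}\label{eq:KO}
\sy=\sy^0+K*h,\qquad o=o^0+e^{-k}\mathsf Jh+O*h,\qquad \mathsf J=\begin{pmatrix}0&1\\1&0\end{pmatrix},
\end{equation}
where the columns of $K$ and $O$ are the boundary displacements and the outgoing data of $Y^+$ and $Y^-$.
For $Y^\nu$ and $c=\tau=0$, the quantities in \eqref{eq:NC} are $N\lesssim k$, $C_\nu=-2k$ and $C_{-\nu}=0$.
Proposition~\ref{prop:transparent} gives
\begin{equation}\label{eq:K}
K=-2\diag\bigl(e^{-ikU_\nu t}\chi_\nu(t)\bigr)+R,\qquad \bigl\|\jp t^{2/3}(|R|+|O|)\bigr\|_{L^2(0,\infty)}\lesssim1 .
\end{equation}

A hat denotes the Laplace transform on $t>0$.
For $\Re s>0$, put
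\[
s_\nu=s+ikU_\nu,\qquad \mathbf s=\diag(s_\nu),\qquad q=\diag(q_\nu)=(1+\beta\mathbf s)^{-1},\qquad \mathcal O=e^{-k}\mathsf J+\widehat O .
\]
Thus $q_-=1$, and $q_+$ is the transform of $\kappa e^{-(\kappa+ikU_+)t}$.
Since $(\partial_t+ikU_\nu)\sy_\nu=o_\nu-h_\nu$, we have $\mathbf s\widehat K=\mathcal O-1$.
The normalized symbol of \eqref{eq:BC2} is
\begin{equation}\label{eq:M}
M(s)=q(1+\mathbf s)\bigl(\beta(1+\mathcal O)-\widehat K\bigr)=1+\beta q+\bigl(1+(\beta-2)q\bigr)\mathcal O-q\widehat K .
\end{equation}

\begin{lemma}[The inverse kernel]\label{lem:inverse}
The matrix $M(s)$ is invertible for $\Re s>0$.
Its inverse is the Laplace transform of a measure $\mathfrak m$ on $[0,\infty)$ with $\int\omega\dd|\mathfrak m|\lesssim1$.
Let $\mathfrak n_\nu$ be the vector measure such that $e^{-ikU_\nu t}\mathfrak n_\nu$ has transform $q_\nu M^{-1}e_\nu$.
Then
\begin{equation}\label{eq:n}
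\int\omega\dd|\mathfrak n_\nu|\lesssim1,\qquad \int\dd\mathfrak n_\nu=0,\qquad
\|\mathfrak n_\nu*(\mathbf 1_{t>0}\chi_\nu)\|_{L^1_\omega}\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{1. Uniform invertibility.}
Let $h\in\mathbb C^2$ and $g=M(s)h$.
Set $Y=\sum_\nu h_\nu\widehat{Y^\nu}(s)$, and define $P,Q$ by \eqref{eq:PQ}.
Then $(s+ikU)Y=P-Q$, $\sy=\widehat Kh$ and $o=\mathcal Oh$.
With $\pi=o+h$, the definition of $M$ gives
\begin{equation}\label{eq:y-lap}
\sy_\nu=\beta_\nu\pi_\nu-\frac{1+\beta_\nu s_\nu}{1+s_\nu}g_\nu .
\end{equation}
The calculation leading to \eqref{eq:energy} yields
\[
\Re s\,\bigl(\|Y'\|^2+k^2\|Y\|^2\bigr)+k^2\int_Ib|Y|^2=-k\Re\sum_\nu\pi_\nu\overline{\sy_\nu}.
\]
Since $\beta_\nu\ge0$ and the fraction in \eqref{eq:y-lap} is bounded, it follows that $k\|Y\|^2\lesssim|\pi||g|$.
Substituting \eqref{eq:y-lap} into $o_\nu-h_\nu=s_\nu\sy_\nu$, we find
\[
h_\nu=\frac{1-\beta_\nu s_\nu}{1+\beta_\nu s_\nu}o_\nu+\frac{s_\nu}{1+s_\nu}g_\nu,\qquad\text{so that}\qquad|h_\nu|\le|o_\nu|+|g_\nu| .
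\]
By \eqref{eq:PQ}, $|o_\nu|\le e^{-1}|h_{-\nu}|+Ck^{1/2}\|Y\|$.
Hence $|h|+|\pi|\lesssim k^{1/2}\|Y\|+|g|\lesssim(|\pi||g|)^{1/2}+|g|$, and so $|h|\lesssim|g|$.
This proves $|M^{-1}|\lesssim1$.

\emph{2. The singular part.}
By \eqref{eq:K} and \eqref{eq:M},
\[
M=A+\diag(d_\nu),\qquad d_\nu=2q_\nu\widehat{\chi_\nu}(s_\nu),\qquad A=A_\infty+\widehat{A_1},
\]
where $A_\infty=\left(\begin{smallmatrix}1&e^{-k}\\-e^{-k}&1\end{smallmatrix}\right)$ and $\|\jp t^{2/3}A_1\|_{L^2}\lesssim1$.
To check the last bound, note that multiplication by $q_+$ is convolution with a measure of mass one and exponential tail.
The kernels of $\beta_+q_+$ and $e^{-k}q_+$ obey the bound because $\kappa\gtrsim1$ and $e^{-k}\kappa^{1/2}\lesssim1$.
In particular $A$ is bounded.
Since $M^{-1}\diag(d_\nu)=1-M^{-1}A$, and similarly on the other side,
\begin{equation}\label{eq:column}
|M^{-1}e_\nu|+|e_\nu^{\mathsf T}M^{-1}|\lesssim(1+|d_\nu|)^{-1}.
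\end{equation}
Moreover, $M^{-1}-A_\infty^{-1}=-M^{-1}(\widehat{A_1}+\diag(d_\nu))A_\infty^{-1}$ is bounded in the Hardy space of the half-plane.
By the Paley--Wiener theorem, $\mathfrak m=A_\infty^{-1}\delta_0+\mathfrak m_1$ with $\|\mathfrak m_1\|_{L^2(0,\infty)}\lesssim1$.

Let $c_\nu=\lim_{t\to\infty}t\chi_\nu(t)\ne0$.
We split the Laplace integral at $t=1/|s|$ and integrate by parts in the tail.
This gives $\widehat{\chi_\nu}(s)=c_\nu\log(1/|s|)+O(1)$ for $|s|\le1$.
Integration by parts also gives $|\widehat{\chi_\nu}(s)|\lesssim1/|s|$.
The identity $t\chi_\nu=c_\nu(1-\chi_\nu)$ then shows that $|\widehat{\chi_\nu}{}'(s)|\lesssim1/|s|$.
Viewing $d_\nu$ as a function of $\xi$, where $s_\nu=i\xi$, we obtain
\[
d_\nu(\xi)=2c_\nu\log\frac1{|\xi|}+O(1)\quad(|\xi|\le1),\qquad |d_\nu'(\xi)|\lesssim\frac1{|\xi|}\quad(\xi\ne0).
\]

\emph{3. Decay of the inverse kernel.}
Put $\ell(\xi)=\log(2+1/|\xi|)$, so that $1+|d_\nu|\gtrsim\ell$.
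Let $\Delta_\delta$ denote the increment by $i\delta$ along the imaginary axis, with $0<\delta<1/4$.
The resolvent identity and \eqref{eq:column} give
\[
\|\Delta_\delta M^{-1}\|_{L^2}\lesssim\|\Delta_\delta\widehat{A_1}\|_{L^2}
+\sum_\nu\Bigl\|\frac{d_\nu(\xi+\delta)-d_\nu(\xi)}{\ell(\xi+\delta)\ell(\xi)}\Bigr\|_{L^2_\xi}.
\]
The first term is $O(\delta^{2/3})$ by Plancherel's theorem.
For $|\xi|\ge2\delta$, the quotient is $O(\delta|\xi|^{-1}\ell(\xi)^{-2})$.
For $|\xi|\le2\delta$, it is $O\bigl(\ell(\delta)^{-2}(1+|\log|1+\delta/\xi||)\bigr)$.
Thus $\|\Delta_\delta M^{-1}\|_{L^2}\lesssim\delta^{1/2}\ell(\delta)^{-2}$.
We take $\delta=1/T$ and use Plancherel's theorem and the Cauchy--Schwarz inequality to obtain
\[
\int_T^{2T}|\mathfrak m_1|\dd t\lesssim T^{1/2}\|\Delta_{1/T}M^{-1}\|_{L^2}\lesssim\log^{-2}T,\qquad T>4 .
\]
Since $\theta<1$, summation over dyadic $T$ gives $\int\omega\dd|\mathfrak m|\lesssim1$.

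\emph{4. The measures $\mathfrak n_\nu$.}
Since $\omega(t+t')\lesssim\omega(t)\omega(t')$, the measures with finite $\omega$-moment form a convolution algebra.
This gives the first bound in \eqref{eq:n}.
The total mass of $\mathfrak n_\nu$ is the limit of $q_\nu M^{-1}e_\nu$ as $s_\nu\to0$, which is zero by \eqref{eq:column}.
Finally, after multiplication by $e^{-ikU_\nu t}$, the function $\mathfrak n_\nu*(\mathbf 1_{t>0}\chi_\nu)$ has transform $\frac12d_\nu M^{-1}e_\nu=\frac12(e_\nu-M^{-1}Ae_\nu)$.
It therefore belongs to the same algebra.
\end{proof}

\subsection{The response to a nonintegrable displacement}

For $\tau\ge0$ and $c\in\R$, define the function of time
\[
Z_\nu(\tau,c)=\mathfrak n_\nu*\bigl(\mathbf 1_{t>\tau}\chi_\nu(t-c)\bigr).
\]
The next lemma shows that moving the center costs only a logarithm of the distance moved.

\begin{lemma}\label{lem:Z}
One has $\|Z_\nu(\tau,\tau)\|_{L^1_\omega}\lesssim\omega(\tau)$, and
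\[
\|Z_\nu(\tau,c)-Z_\nu(\tau,c')\|_{L^1_\omega}\lesssim\omega(\tau+|c|+|c'|)\,\omega(c-c'),\qquad
\|Z_\nu(\tau,c)\|_{L^1_\omega}\lesssim\omega(\tau+|c|)^2 .
\]
\end{lemma}

\begin{proof}
The first bound is a translate of the last estimate in \eqref{eq:n}.
The third follows from the other two with $c'=\tau$.
For the second, set
\[
\Psi(t)=\mathbf 1_{t>\tau}\bigl(\chi_\nu(t-c)-\chi_\nu(t-c')\bigr),\qquad L=|c-c'|,\qquad L_*=\tau+|c|+|c'| .
\]
Since $\mathfrak n_\nu$ has zero mass,
\begin{equation}\label{eq:zero-mass}
\|\mathfrak n_\nu*\Psi\|_{L^1_\omega}\le\int\|\Psi(\cdot-a)-\Psi\|_{L^1_\omega}\dd|\mathfrak n_\nu|(a).
\end{equation}
We have $|\chi_\nu(t)|\lesssim\jp t^{-1}$ and $|\chi_\nu(t)-\chi_\nu(t')|\lesssim|t-t'|\jp t^{-1}\jp{t'}^{-1}$.
Also, for all $c_1,c_2\in\R$,
\[
\int_\R\frac{|c_1-c_2|\,\omega(t)}{\jp{t-c_1}\jp{t-c_2}}\dd t\lesssim\omega(|c_1|+|c_2|)\log(e+|c_1-c_2|).
\]
Estimating $\Psi(\cdot-a)$ and $\Psi$ separately bounds the integrand in \eqref{eq:zero-mass} by $C\omega(L_*+a)\log(e+L)$.
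Comparing each of the two terms of $\Psi$ with its own translate bounds it by $C\omega(L_*+a)\log(e+a)$.
In the latter comparison, the cutoff contributes only the integral over $(\tau,\tau+a)$.

Since $\theta\ge1/2$ and $L\le L_*$, the minimum of the two logarithms is at most $\omega(L)\omega(a)$, and also at most $\omega(L)\omega(L_*)$.
Using $\omega(L_*+a)\lesssim\omega(L_*)+\omega(a)$, we conclude that the integrand is $O(\omega(L_*)\omega(L)\omega(a))$.
The first bound in \eqref{eq:n} completes the proof.
\end{proof}

\section{The linear velocity estimate with prescribed sources}\label{sec:linear}

We return to the boundary conditions \eqref{eq:BC}.
Fix $k\ge1$, and suppose that the bulk source is a finite sum
\[
G_k=\sum_{l+m=k}B_lF_m,
\]
where the matrices $B_l$ and the vectors $F_m$ are continuous in time with values in $\mathfrak A$.
Let $\vartheta_k$ be continuous.
With $\Lambda$ as in Lemma~\ref{lem:product}, set
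\begin{equation}\label{eq:cG}
\cG_k(t)=\sum_{l+m=k}\Lambda^2\|B_l\|_{\cS_l(t)}\|F_m\|_{\cV_m(t)}+|k|\omega(t)|\vartheta_k| .
\end{equation}
By linearity, $\vv_k=\vv^{\mathrm{lin}}[Y]+\vv^{\mathrm{src}}$.
Here $\vv^{\mathrm{lin}}[Y]$ is given by \eqref{eq:PQ}--\eqref{eq:BC} with $G=0$ and $\vartheta=0$, and $\vv^{\mathrm{src}}$ is given by the same formulas with $Y=0$.

\begin{proposition}[Forced linear estimate]\label{prop:linear}
One has $\|\vv^{\mathrm{src}}\|_{\cV_k(t)}\lesssim\cG_k(t)$.
If $Y=\eta_k$ solves \eqref{eq:PQ}--\eqref{eq:BC} with $Y(0)\in H^2(I)$ and $Y(0,-1)=0$, then for every $T\ge0$,
\begin{equation}\label{eq:linear}
\|(\nabla\eta)_k(T)\|_{\cS_k(T)}+k\int_0^T\bigl(\|\vv_k\|_{\cV_k(t)}+\kappa\omega(t)|f_k|\bigr)\dd t
\lesssim k^{3/2}\|Y(0)\|_{H^2}+k\int_0^T\cG_k\dd t .
\end{equation}
\end{proposition}

We first treat the homogeneous problem with a datum given as a sum of packets.
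The boundary responses of these packets are summed before taking the norm, because they cancel in the application.

\begin{lemma}[The homogeneous problem]\label{lem:homogeneous}
Let $Y$ solve \eqref{eq:PQ}--\eqref{eq:BC} for $t\ge\tau\ge0$, with $G=0$, $\vartheta=0$ and $Y(\tau,-1)=0$.
Suppose that $Y(\tau)=\sum_nY_n$ with $Y_n\in H^2(I)$.
Given numbers $c_n\in\R$, define $N_n$ and $C_{n,\nu}$ by \eqref{eq:NC} for the pair $(Y_n,c_n)$, and assume that
\[
\mathcal C=\sum_n\wV(\tau,c_n)N_n+\sum_\nu\Bigl\|\sum_nC_{n,\nu}Z_\nu(\tau,c_n)\Bigr\|_{L^1_\omega}<\infty .
\]
Then
\[
\sup_{t\ge\tau}\|(ikY,Y')\|_{\cS_k(t)}+k\int_\tau^\infty\|\vv^{\mathrm{lin}}[Y]\|_{\cV_k(t)}\dd t\lesssim\mathcal C .
\]
\end{lemma}

\begin{proof}
\emph{1. The incoming data.}
Let $Y^0$ be the sum of the transparent solutions with data $Y_n$.
We insert \eqref{eq:KO} into \eqref{eq:BC2} and take the Laplace transform with time origin $\tau$.
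This is permitted for large $\Re s$, since $Y$ solves a linear equation with bounded generator.
Using $\mathbf s\widehat{\sy^0}=\widehat{o^0}+\sy^0(\tau)$, we obtain
\begin{equation}\label{eq:h}
M\widehat h=q(1+\mathbf s)\bigl(\widehat{\sy^0}-\beta\widehat{o^0}\bigr)
=q\widehat{\sy^0}+q\,\sy^0(\tau)+\bigl((2-\beta)q-1\bigr)\widehat{o^0}.
\end{equation}
Since $\sy^0_-(\tau)=0$, the middle term is the transform of an integrable function.
By Proposition~\ref{prop:transparent},
\begin{equation}\label{eq:y0}
k\sy^0_\nu=e^{-ikU_\nu(t-\tau)}\sum_nC_{n,\nu}\chi_\nu(t-c_n)+R^0_\nu,\qquad
\|R^0\|_{L^1_\omega}+k\|o^0\|_{L^1_\omega}\lesssim\sum_n\omega(c_n)N_n .
\end{equation}
Also $k|\sy^0(\tau)|\lesssim\sum_nN_n$.
The explicit sum in \eqref{eq:y0} contributes $e^{-ikU_\nu(t-\tau)}\sum_nC_{n,\nu}Z_\nu(\tau,c_n)$ to $kh$.
Lemma~\ref{lem:inverse} controls the other terms in \eqref{eq:h}, and so
\begin{equation}\label{eq:h-bound}
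k\|h\|_{L^1_\omega}\lesssim\mathcal C .
\end{equation}

\emph{2. The velocity.}
By Proposition~\ref{prop:transparent}(1), \eqref{eq:g} and \eqref{eq:w2}, the transparent solution with datum $Y_n$ contributes $O(\wV(\tau,c_n)N_n)$ to $k\int\|(P,Q)\|_{\cV_k(t)}\dd t$.
In the same way, $Y^\nu(t-t')$ has center $t'$ and contributes $O(k\omega(t'))$.
The exponentials in \eqref{eq:PQ} are packets with center $t$, and they contribute $O(k\|h\|_{L^1_\omega})$.
The velocity estimate now follows from \eqref{eq:superpose} and \eqref{eq:h-bound}.

\emph{3. The state.}
By \eqref{eq:evol},
\begin{equation}\label{eq:free}
(ikY,Y')(t)=e^{-ik(t-\tau)U}(ikY,Y')(\tau)+ik\int_\tau^te^{-ik(t-t')U}(V,-W)(t')\dd t' .
\end{equation}
Free transport preserves labels and amplitudes.
Hence Step~2 and the first inequality in \eqref{eq:w2} bound the sum over packets in the $\cS_k(t)$ norm by $C\mathcal C$.

\emph{4. Decay on the boundary.}
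By \eqref{eq:free} and Step~2, the function $e^{ikU_\nu(t-\tau)}(ikY,Y')(t,z_\nu)$ has a limit as $t\to\infty$, and it differs from this limit by $O(\mathcal C/\omega(t))$.
It remains to show that the limit is zero.
By \eqref{eq:BC2} and Step~2, $\sy$ is integrable in time, so the first component of the limit vanishes.

For the second component, set $C_\nu(t)=e^{ikU_\nu(t-\tau)}(Y'+\nu kY)(t,z_\nu)$.
Then $C_\nu(\tau)=\sum_nC_{n,\nu}$, and \eqref{eq:C-evol} gives $C_\nu'=-2ke^{ikU_\nu(t-\tau)}h_\nu$.
By \eqref{eq:KO}, \eqref{eq:K} and \eqref{eq:y0}, the function
\[
\sum_nC_{n,\nu}\chi_\nu(t-c_n)+\int_\tau^t\chi_\nu(t-t')C_\nu'(t')\dd t'
\]
differs from $ke^{ikU_\nu(t-\tau)}\sy_\nu$ by an integrable function, so it is integrable.
We integrate it over $(\tau,T)$, divide by $\log T$, and let $T\to\infty$.
The integral of $|\chi_\nu|$ over any interval of length at most $T$ is $O(\log T)$, so dominated convergence applies.
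With $c_\nu=\lim t\chi_\nu(t)\neq0$, it gives
\[
c_\nu\Bigl(C_\nu(\tau)+\int_\tau^\infty C_\nu'\dd t\Bigr)=0 .
\]
Thus $C_\nu(\infty)=0$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
\emph{1. The instantaneous velocity.}
Fix a time $\tau$.
By linearity, it suffices to consider one product $G=BF$ together with $\vartheta$.
Choose representations
\[
B=\sum_ne^{-i(l\tau-\lambda_n)U}\phi_n,\qquad F=\sum_jF^j,\qquad F^j=e^{-i(m\tau-\lambda_j')U}\psi_j,
\]
that attain the norms of $B$ and $F$ within a factor of two.
Then $G=\sum_{n,j}G^{nj}$, where $G^{nj}$ has center $c_{nj}=(\lambda_n+\lambda_j')/k$ and amplitude $\phi_n\psi_j$.
By \eqref{eq:w3} and \eqref{eq:amp},
\begin{equation}\label{eq:sum}
\sum_{n,j}\wV(\tau,c_{nj})\|\phi_n\psi_j\|_k\lesssim\cG_k(\tau).
\end{equation}
Let $(W^{nj},V^{nj})$ be the velocity given by \eqref{eq:PQ} and \eqref{eq:evol} with $Y=0$, $h=0$ and source $G^{nj}$.
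Then $\vv^{\mathrm{src}}$ is the sum of these velocities and of the velocity produced by incoming data $h$, where \eqref{eq:BC} gives
\[
|h|\lesssim\|G\|_{L^\infty}+k|\vartheta|\lesssim\cG_k(\tau)/\omega(\tau).
\]
Lemma~\ref{lem:T} and \eqref{eq:sum} now show that $\|\vv^{\mathrm{src}}\|_{\cV_k(\tau)}\lesssim\cG_k(\tau)$.

\emph{2. The cancellation on the boundary.}
The function
\[
V^{\mathrm{src}}(\tau)=\sum_{n,j}V^{nj}+\sum_\nu h_\nu Y^\nu(0)
\]
vanishes at $z=-1$.
We use it as the datum in Lemma~\ref{lem:homogeneous}, with centers $c_{nj}$ and $\tau$, and we claim that
\begin{equation}\label{eq:cost}
\mathcal C\lesssim k\,\cG_k(\tau).
\end{equation}
The last sum contributes $O(k\omega(\tau)|h|)$, by \eqref{eq:w1} and the first bound of Lemma~\ref{lem:Z}.
For the other terms, we have $(V^{nj})'=-ikW^{nj}$.
Lemma~\ref{lem:T} gives $N_{nj}\lesssim k\|\phi_n\psi_j\|_k$, so \eqref{eq:sum} controls the first part of $\mathcal C$.

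Since the incoming data of $V^{nj}$ vanish, \eqref{eq:evol} gives
\[
C_{nj,\nu}=ikG^{nj}_1(z_\nu),\qquad\text{and hence}\qquad \sum_nC_{nj,\nu}=ik(BF^j)_1(z_\nu).
\]
With $c_j=\lambda_j'/k$, we can therefore write
\[
\sum_{n,j}C_{nj,\nu}Z_\nu(\tau,c_{nj})
=\sum_{n,j}C_{nj,\nu}\bigl(Z_\nu(\tau,c_{nj})-Z_\nu(\tau,c_j)\bigr)+ik\sum_j(BF^j)_1(z_\nu)Z_\nu(\tau,c_j).
\]
By Lemma~\ref{lem:Z}, the $L^1_\omega$ norm of the right-hand side is at most a constant times
\[
k\sum_{n,j}\|\phi_n\|_l\|\psi_j\|_m\,\omega\Bigl(\tau+\frac{|\lambda_n|+|\lambda_j'|}k\Bigr)\omega\Bigl(\frac{\lambda_n}k\Bigr)
+k|B(z_\nu)|\sum_j\|\psi_j\|_m\,\omega\Bigl(\tau+\frac{|\lambda_j'|}k\Bigr)^2 .
\]
The first sum is $O(k\cG_k)$ by \eqref{eq:w3} and \eqref{eq:amp}.
By \eqref{eq:w1} and \eqref{eq:amp}, the second is
\[
O\bigl(k\Lambda\,\omega(\tau)|B(z_\nu)|\,\|F\|_{\cV_m(\tau)}\bigr).
\]
This is also $O(k\cG_k)$, because of the boundary term in the $\cS_l$ norm.
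We have proved \eqref{eq:cost}.

\emph{3. Duhamel's formula.}
Let $\mathsf S(t)$ be the solution operator of the homogeneous problem.
Then
\[
Y(t)=\mathsf S(t)Y(0)+\int_0^t\mathsf S(t-\tau)V^{\mathrm{src}}(\tau)\dd\tau
\]
in the Banach space $\{Y:Y,Y'\in\mathfrak A\}$.
For the initial datum we take the single center $c=0$, which gives $\mathcal C\lesssim k^{3/2}\|Y(0)\|_{H^2}$.
Lemma~\ref{lem:homogeneous}, \eqref{eq:cost}, Step~1 and Minkowski's inequality give the bounds for $\nabla\eta$ and $\vv$ in \eqref{eq:linear}.
The bound for $f_k$ follows from $\kappa f_k=i(W+G_1)(0)-k\vartheta$, which is the second condition in \eqref{eq:BC}.
\end{proof}

\section{Global well-posedness}\label{sec:global}

We construct the solution by truncating the frequency in $x$.
Proposition~\ref{prop:linear} gives bounds that are uniform in the truncation and in time.
A comparison estimate on finite intervals then gives convergence and uniqueness.
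From now on, $\kappa_{-k}=\kappa_k$.

\subsection{Uniform bounds}

Let $\mathbb P_n$ be the projection onto $|k|\le n$.
We solve \eqref{eq:system} with datum $\mathbb P_n\eta^\ini$ and with the sources \eqref{eq:sources} replaced by $\mathbb P_nG$ and $\mathbb P_n\vartheta$.
For a radius $\varrho(t)\in[r,3r/2]$, set
\begin{gather*}
X=\sum_ke^{\varrho|k|}\|(\nabla\eta)_k\|_{\cS_k(t)},\qquad
X_1=\sum_k|k|e^{\varrho|k|}\|(\nabla\eta)_k\|_{\cS_k(t)},\\
\mathcal I=\sum_ke^{\varrho|k|}\bigl(\jp k\|\vv_k\|_{\cV_k(t)}+|k|\kappa_k\omega(t)|f_k|\bigr).
\end{gather*}
We define the radius by
\[
\varrho'=-C_1\mathcal I,\qquad \varrho(0)=3r/2,
\]
where $C_1$ is chosen below.

\begin{proposition}\label{prop:uniform}
If $\varepsilon$ is sufficiently small, the truncated solution is global, $\varrho\ge r$, and
\begin{equation}\label{eq:uniform}
\sup_{t\ge0}X(t)+\int_0^\infty\mathcal I\dd t\lesssim\varepsilon,
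\end{equation}
uniformly in $n$.
\end{proposition}

\begin{proof}
\emph{1. The sources.}
For $k=l+m$ and $\varrho\ge r$,
\begin{equation}\label{eq:Lambda}
\Lambda^2e^{\varrho|k|}=\Lambda^2e^{-\varrho(\Lambda-1)}e^{\varrho|l|}e^{\varrho|m|}\lesssim e^{\varrho|l|}e^{\varrho|m|}.
\end{equation}
By Lemma~\ref{lem:product}, the norm defining $X$ is therefore an algebra norm, up to a constant.
The entries of $\mathsf B$ are power series in $\nabla\eta$ without constant term.
If $X\le\delta$ with $\delta$ small, the norms of $\mathsf B(\nabla\eta)$ corresponding to $X$ and $X_1$ are $O(X)$ and $O(X_1)$.

The power series of the function $n$ in \eqref{eq:sources} starts at degree three.
In each of its terms, we use $|k_1+\dots+k_j|^3\le j^2\sum_i|k_i|^3$.
Together with $\sigma k^4\le|k|\kappa_k$, this gives
\[
\omega(t)\sum_kk^2e^{\varrho|k|}|\vartheta_k|\lesssim X^2\omega(t)\sum_k\sigma k^4e^{\varrho|k|}|f_k|\le X^2\mathcal I .
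\]
Define $\cG_k$ by \eqref{eq:cG} for every $k\in\mathbb Z$, with $B=\mathsf B(\nabla\eta)$ and $F=\vv$.
Using \eqref{eq:Lambda} and $\jp k\le|l|+\jp m$, we obtain
\begin{equation}\label{eq:source-sum}
\sum_k\jp ke^{\varrho|k|}\cG_k\lesssim(X+X_1)\mathcal I .
\end{equation}

\emph{2. Local existence.}
Given $\eta$, the equation for $\vv$ is linear.
By the first assertion of Proposition~\ref{prop:linear}, and by Lemma~\ref{lem:product} for $k=0$, the map $\vv\mapsto\vv^{\mathrm{src}}$ has Lipschitz constant $O(X)$ in the norm $\sum_ke^{\varrho|k|}\|\cdot\|_{\cV_k(t)}$.
For small $\delta$ and $X\le2\delta$, the equation therefore has a unique solution, which is Lipschitz in $\eta$.
The truncated system is thus an ordinary differential equation for finitely many functions $\eta_k$ with $\eta_k,\eta_k'\in\mathfrak A$.
Its solution can be continued as long as $X\le\delta$ and $\varrho\ge r$.

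\emph{3. The decreasing radius.}
For $k\ne0$, \eqref{eq:linear} has the form $x_k(T)+\int_0^Ti_k\le a_k+\int_0^Tg_k$ for every $T$, where $x_k$ is the state norm.
Let $\varphi=e^{\varrho|k|}$, so that $-\varphi'=C_1|k|\mathcal I\varphi\ge0$.
We multiply the inequality at time $T$ by $\varphi(T)$, and add its integral over $(0,T)$ against $-\varphi'$.
Integration by parts yields
\[
\varphi(T)x_k(T)+C_1\int_0^T|k|\mathcal I\varphi x_k\dd t+\int_0^T\varphi i_k\dd t\le\varphi(0)a_k+\int_0^T\varphi g_k\dd t .
\]
For $k=0$, Lemma~\ref{lem:product} gives $\|\vv_0\|_{\cV_0(t)}\lesssim\cG_0$.
Summing over $k$ and using \eqref{eq:source-sum}, we find
\[
X(T)+C_1\int_0^TX_1\mathcal I\dd t+\int_0^T\mathcal I\dd t\le C_0\varepsilon+C_0\int_0^T(X+X_1)\mathcal I\dd t,
\]
where $C_0$ is independent of $C_1$.
We take $C_1=C_0$ and decrease $\delta$ so that $C_0\delta\le1/2$.
Then $X(T)+\frac12\int_0^T\mathcal I\dd t\le C_0\varepsilon$ and $\varrho(T)\ge3r/2-2C_0^2\varepsilon$.
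For small $\varepsilon$, both continuation conditions are strictly improved.
This proves the proposition.
\end{proof}

We record the decay that follows from \eqref{eq:uniform}.
For $k\ge1$ and a packet with center $c$, integration by parts gives
\begin{equation}\label{eq:mix}
\sup_z\Bigl|\int_{-1}^ze^{-ik(t-c)U}\phi\dd z'\Bigr|\lesssim\frac{k^{1/2}\|\phi\|_k}{\jp{t-c}} .
\end{equation}
Since $\eta_k=\int_{-1}^z\eta_k'$ and $\jp{t-c}^{-1}\lesssim\wS(t,c)/\omega(t)$, it follows that $|\eta(t)|_{r'}\lesssim_{r'}\varepsilon/\omega(t)$ for $r'<r$.
By \eqref{eq:sup}, the same bound holds for $\vv$; here the term $\mathsf B\vv$ is absorbed on the left.
Including the boundary term of the $\cS_k$ norm, we have
\begin{equation}\label{eq:decay}
|\eta(t)|_{3r/4}+|\vv(t)|_{3r/4}+\sum_\nu\|\eta_z(t,\cdot,z_\nu)\|_{L^\infty(\T)}\lesssim\frac{\varepsilon}{\omega(t)} .
\end{equation}
For $p>1$, the function $\jp{t-c}^{-1}$ is bounded in $L^p_t$, uniformly in $c$.
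Applying \eqref{eq:mix} and Minkowski's inequality to the Duhamel formula for $D(\eta_k')=-ikW_k$ gives
\begin{equation}\label{eq:Lp}
\|\eta\|_{L^p_tL^\infty}\lesssim_p\sum_{k\ge1}k^{1/2}\Bigl(\|(\eta^\ini_k)'\|_k+k\int_0^\infty\|W_k\|_{\cV_k(t)}\dd t\Bigr)\lesssim\varepsilon .
\end{equation}

\subsection{Comparison on finite intervals}

\begin{lemma}\label{lem:compare}
There is $\delta_1>0$ with the following property.
Let $(\eta^j,\vv^j)$, $j=1,2$, solve \eqref{eq:system} on $[0,T]$ with the same $\sigma$, with $\eta^j$ of zero $x$-average, and with sources that differ from \eqref{eq:sources} by $G^j_*$ and $\vartheta^j_*$.
Assume that $|\nabla\eta^j|_{r/2}+|\vv^j|_{r/2}\le\delta_1$, and set
\[
\mathfrak e=|\nabla(\eta^1-\eta^2)(0)|_0+\sum_j\sup_{t\le T}\bigl(|\jp{\partial_x}G^j_*|_0+|\partial_x^2\vartheta^j_*|_0\bigr).
\]
Then $\sup_{t\le T}|\nabla(\eta^1-\eta^2)|_0$ is bounded by a function of $(\mathfrak e,T)$ that vanishes at $\mathfrak e=0$ and tends to zero with $\mathfrak e$.
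\end{lemma}

\begin{proof}
For a solution of \eqref{eq:system} with prescribed sources, put $\mathcal J=|\jp{\partial_x}\vv|_0+\sum_k|k|\kappa_k|f_k|$.
The second inequality in \eqref{eq:sup} controls $\int\kappa_k|f_k|\dd t$.
The first one and \eqref{eq:evol} then give
\begin{equation}\label{eq:finite}
|\nabla\eta(t)|_0+\int_0^t\mathcal J\lesssim|\nabla\eta(0)|_0+\int_0^t\bigl(|\nabla\eta|_0+|\jp{\partial_x}G|_0+|\partial_x^2\vartheta|_0\bigr).
\end{equation}
We apply this to the difference $\eta=\eta^1-\eta^2$.
The norms $|\jp{\partial_x}^j\cdot|_0$ are algebra norms up to a constant, and they are dominated by $|\cdot|_{r/2}$.
Hence the differences of the sources satisfy
\[
|\jp{\partial_x}G|_0+|\partial_x^2\vartheta|_0\lesssim\delta_1\mathcal J+|\jp{\partial_x}\nabla\eta|_0+\mathfrak e .
\]
For small $\delta_1$, the first term is absorbed in \eqref{eq:finite}.
Let $d=|\nabla\eta|_0$.
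Splitting the frequencies at $|k|=C\log(e+1/d)$ gives $|\jp{\partial_x}\nabla\eta|_0\lesssim d\log(e+1/d)$.
Thus
\[
d(t)\lesssim(1+T)\mathfrak e+\int_0^td\log(e+1/d),
\]
and Osgood's lemma \cite[Lemma~3.4]{BCD} gives the conclusion.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:uniform} and \eqref{eq:decay}, the truncated solutions satisfy the hypotheses of Lemma~\ref{lem:compare}, with errors that tend to zero as $n\to\infty$.
Hence $\nabla\eta$ converges in $|\cdot|_0$, locally uniformly in time.
By interpolation it converges in $|\cdot|_{r'}$ for every $r'<r$.
By \eqref{eq:sup}, $\vv$ then converges in $|\cdot|_{r/2}$.
The limit is a tangentially analytic solution.
The bounds \eqref{eq:uniform}, \eqref{eq:decay} and \eqref{eq:Lp} give \eqref{eq:main-bound} and \eqref{eq:main-decay} by Fatou's lemma.

For uniqueness, suppose that another tangentially analytic solution has the same $\eta$ as ours at some time.
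By \eqref{eq:sup}, it has the same $\vv$ at that time.
By continuity, it satisfies the smallness hypothesis of Lemma~\ref{lem:compare} for a short time afterwards, so the two solutions continue to agree.

The functions $\eta$, $V$, $\eta_x$ and $\Pi_x$ are $C^1$ in $(x,z)$, by \eqref{eq:system} and analyticity in $x$.
So are $w=-(\Pi_x+\eta_xV)/(1+\eta_x^2)$ and $v=V+\eta_xw$.
Since $\eta_t$ is continuous and $J\ge1/2$, we obtain a classical solution of \eqref{eq:IPM}, with $\rho_y\circ\Phi=\gamma'/J<0$.

Finally,
\begin{equation}\label{eq:profile-evol}
\partial_t\bigl[(\eta_x,\eta_z)(t,x+tU(z),z)\bigr]=(V_x,-W_x)(t,x+tU(z),z).
\end{equation}
By \eqref{eq:main-bound}, the right-hand side is $O(\varepsilon)$ in $L^1_\omega L^\infty$.
This gives \eqref{eq:main-scatter}.
The limit $a_\infty$ vanishes on the boundary by \eqref{eq:decay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sigma}]
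The function $\eta^\sigma$ solves the system without surface tension with the error $\vartheta_*=\sigma H(f^\sigma)$.
This error is $O(\sigma)$ by \eqref{eq:main-bound}.
Lemma~\ref{lem:compare} gives convergence on every interval $[0,T]$.
By \eqref{eq:profile-evol}, for $t\ge T$,
\[
\|\nabla(\eta^\sigma-\eta^0)(t)\|_{L^\infty}\le\|\nabla(\eta^\sigma-\eta^0)(T)\|_{L^\infty}+C\varepsilon/\omega(T).
\]
We let $\sigma\to0$ and then $T\to\infty$.
\end{proof}

\section{Optimality of the logarithmic rate}\label{sec:sharp}

We reduce Theorem~\ref{thm:sharp} to the linear problem at $k=1$.
There the lower bound comes from the Laplace transform at the velocity of the bed.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $Y$ solve the homogeneous problem \eqref{eq:PQ}--\eqref{eq:BC} with $k=1$ and datum $Y^\ini\in C_c^\infty(I)$.
The sources of $\eta^{(\tau)}$ are $O(\tau^2)$.
By \eqref{eq:finite} and Gronwall's inequality, $\tau^{-1}\nabla\eta^{(\tau)}$ converges to $\nabla\Re(e^{ix}Y)$, uniformly on bounded time intervals.
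It therefore suffices to choose $Y^\ini$ so that
\begin{equation}\label{eq:false}
|Y'(t,-1)|\le C\log^{-\theta'}(e+t)\qquad\text{for all }t\ge0
\end{equation}
fails for every $\theta'>1$ and every $C$.

By Lemma~\ref{lem:homogeneous}, $Y$ and $Y'$ are bounded.
We take the Laplace transform at $s=\delta-iU_-$, with $0<\delta<1/2$, and put $D_\delta=\delta+i(U-U_-)$.
Equations \eqref{eq:evol}, \eqref{eq:BC} and \eqref{eq:two} give
\[
(D_\delta\widehat Y')'-(D_\delta+b)\widehat Y=(Y^\ini)''-Y^\ini,\qquad
\widehat Y(-1)=0,\qquad (D_\delta\widehat Y'+\kappa\widehat Y)(0)=0 .
\]
Let $\psi_\delta$ solve the homogeneous equation with $\psi_\delta(0)=1$ and $(D_\delta\psi_\delta')(0)=-\kappa$.
Green's identity gives
\begin{equation}\label{eq:green}
\delta\,\widehat Y'(-1)\,\psi_\delta(-1)=-\int_I\bigl((Y^\ini)''-Y^\ini\bigr)\psi_\delta\dd z .
\end{equation}
Let $m(z)$ be the supremum of $|D_\delta\psi_\delta'|$ on $[z,0]$.
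Since $|D_\delta|\gtrsim\delta+z+1$,
\[
|\psi_\delta(z)|\lesssim1+m(z)\log\frac3{\delta+z+1},\qquad m(z)\lesssim1+\int_z^0|\psi_\delta| .
\]
Gronwall's inequality gives $m\lesssim1$, and hence $|\psi_\delta(-1)|\lesssim\log(1/\delta)$.

As $\delta\to0$, $\psi_\delta$ converges locally uniformly on $(-1,0]$ to the solution $\psi_0$ with $\delta=0$.
We claim that $\psi_0''-\psi_0$ does not vanish identically.
Otherwise the equation would reduce to $iU'\psi_0'=b\psi_0$, that is, to $\psi_0'=i\cot\alpha\,\psi_0$.
This gives $\psi_0''=-\cot^2\alpha\,\psi_0$, which contradicts $\psi_0''=\psi_0$ and $\psi_0(0)=1$.

We can thus choose $Y^\ini\in C_c^\infty(I)$ so that the right-hand side of \eqref{eq:green} has a nonzero limit.
Then $\delta|\widehat Y'(-1)|\ge c_0/\log(1/\delta)$ for some $c_0>0$ and all small $\delta$.
On the other hand, \eqref{eq:false} would give $\delta|\widehat Y'(-1)|\le C'\log^{-\theta'}(1/\delta)$.
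These two bounds are incompatible when $\theta'>1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCD} H. Bahouri, J.-Y. Chemin, and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem{BMN} S. A. Banihashemi, S. Mohammadkhani, and H. Q. Nguyen, \emph{Sharp stability and instability of stratified steady states for the incompressible porous media equation}, arXiv:2609.37397.

\bibitem{BM} J. Bedrossian and N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. Inst. Hautes \'Etudes Sci. 122 (2015).

\bibitem{BCSW} R. Bianchini, T. Crin-Barat, L.-Y. Shou, and S. Wang, \emph{Sharp asymptotic stability of the IPM equation in $\R^2$ via isopycnal coordinates}, arXiv:2611.06241.

\bibitem{CCL} \'A. Castro, D. C\'ordoba, and D. Lear, \emph{Global existence of quasi-stratified solutions for the confined IPM equation}, Arch. Ration. Mech. Anal. 232 (2019).

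\bibitem{Chemin} J.-Y. Chemin, \emph{Le syst\`eme de Navier--Stokes incompressible soixante dix ans apr\`es Jean Leray}, S\'emin. Congr. 9, Soc. Math. France, 2004.

\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source}, arXiv:2410.22920.

\bibitem{Dai} M. Dai, \emph{Finite-time blowup for 2D unforced IPM}, arXiv:2610.06712.

\bibitem{Elgindi} T. M. Elgindi, \emph{On the asymptotic stability of stationary solutions of the inviscid incompressible porous medium equation}, Arch. Ration. Mech. Anal. 225 (2017).

\bibitem{HIZ} S. He, S. Iyer, and W. Zhao, \emph{Nonlinear inviscid damping of Couette flow with vorticity perturbations supported up to the boundary}, arXiv:2610.29975.

\bibitem{IJ} A. D. Ionescu and H. Jia, \emph{Nonlinear inviscid damping near monotonic shear flows}, Acta Math. 230 (2023).

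\bibitem{LN} M. Latocca and H. Q. Nguyen, \emph{Well-posedness of the free boundary incompressible porous media equation}, arXiv:2503.19409.

\bibitem{MZ} N. Masmoudi and W. Zhao, \emph{Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. 199 (2024).

\bibitem{MV} C. Mouhot and C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011).

\bibitem{Park} J. Park, \emph{Stability analysis of the incompressible porous media equation and the Stokes transport system via energy structure}, 2025.

\bibitem{RM} A. Rogerson and E. Meiburg, \emph{Shear stabilization of miscible displacement processes in porous media}, Phys. Fluids A 5 (1993).

\bibitem{WY} L. Wan and J. Yang, \emph{On the free-boundary incompressible porous media equations with surface tension}, arXiv:2611.11818.

\bibitem{WZZ} D. Wei, Z. Zhang, and H. Zhu, \emph{Linear inviscid damping for the $\beta$-plane equation}, Comm. Math. Phys. 375 (2020).

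\bibitem{Zheng} F. Zheng, \emph{Finite-time blowup of the IPM equation from smooth initial data without forcing}, arXiv:2610.06544.

\bibitem{Zillinger} C. Zillinger, \emph{Linear inviscid damping for monotone shear flows in a finite periodic channel, boundary effects, blow-up and critical Sobolev regularity}, Arch. Ration. Mech. Anal. 221 (2016).

\end{thebibliography}

\end{document}
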